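\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{remark}[equation]{Remark}
\newtheorem{conj}[equation]{Conjecture}
\newtheorem{claim}[equation]{Claim}
\newcommand{\R}{\mathbb R}
\newcommand{\n}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\td}{\widetilde}
\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\dist}{dist}

\title{The Arnold--Thom conjecture beyond analytic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a \L ojasiewicz gradient inequality forces the unit tangents of gradient flow lines to converge in three settings. The first is the arrival time of a mean convex mean curvature flow in $\R^{n+1}$ near a degenerate cylindrical singularity with any number of Euclidean directions. There we also prove the inequality whenever a formal series attached to the singularity has finite Milnor number. The other two are functions of finite smoothness and parabolic gradient flows in the sense of Simon.
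\end{abstract}
\maketitle

\section{\bf Introduction}

Near a critical point $p$, an analytic function satisfies the \L ojasiewicz inequality
\begin{equation}\label{Loj}
|f-f(p)|^\theta\le C|\n f|\quad\text{for some }\theta\in[1/2,1).
\end{equation}
Consequently, a gradient flow line that accumulates at $p$ converges to $p$. Thom predicted that its secants converge, which Kurdyka--Mostowski--Parusi\'nski proved in \cite{KMP}. Arnold \cite{A} asked for more.

\begin{conj}[Arnold--Thom]\label{conj}
The unit tangents of a non-constant gradient flow line of an analytic function converge whenever the flow line has a limit point.
\end{conj}

Colding--Minicozzi \cite{CM19} proposed the same statement for the arrival time $u$ of a closed mean convex mean curvature flow in $\R^{n+1}$. This function solves
\begin{equation}\label{arv}
\mathcal Q(u):=\Delta u-\frac{\n^2u(\n u,\n u)}{|\n u|^2}+1=0.
\end{equation}
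Its level sets are the time slices of the flow, with mean curvature $H=1/|\n u|$. It is $C^{1,1}$ but usually not $C^2$. Colding--Minicozzi settled the $C^2$ case. Lee--Zhu \cite{LZ} settled neck singularities, and singularities whose non-trivial special limit flows are all cylinders.

In these cases a flow line either arrives transversally to the axis of the tangent cylinder or travels along a one-dimensional axis. We study flow lines that travel along an axis of arbitrary dimension, where there is room to spiral.

\subsection{Main results}
Let $p$ be a singularity modeled on $\R^k\times S^{n-k}$, with $1\le k<n$. We call $p$ \emph{degenerate} if there is $\kappa>0$ such that, at every large time $\tau$, the rescaled flow is a graph over the cylinder in the ball of radius $e^{\kappa\tau}$, with $C^2$ norm at most $e^{-\kappa\tau}$. By Sun--Wang--Xue \cite[Theorem 1.4 and its proof]{SWX}, these are the singularities at which the rescaled flow converges exponentially.

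In Lemma \ref{lem:match} we attach to such a point a formal power series $F_p$ in $k$ variables, of order at least three. It describes the collapsing time of the cylinder as a function on the axis.

\begin{thm}\label{thm:main}
Let $u$ be the arrival time of a closed mean convex flow in $\R^{n+1}$, and let $p$ be a degenerate singularity, with $n$ and $k$ arbitrary.
\begin{enumerate}
\item If a flow line $\gamma$ converges to $p$, and $H\le C|\gamma-p|^{-L}$ along $\gamma$ for some $L$, then $\gamma$ has finite length and its unit tangents converge.
\item If $u$ satisfies \eqref{Loj} near $p$, then every flow line with $p$ as a limit point converges to $p$, and its unit tangents converge.
\item If $F_p$ has finite Milnor number, then $p$ is an isolated singularity and $u$ satisfies \eqref{Loj} near $p$.
\end{enumerate}
\end{thm}

Formal series with infinite Milnor number form a set of infinite codimension \cite{To}. Theorem \ref{thm:main} does not settle the whole conjecture of Colding--Minicozzi. It leaves open degenerate singularities where \eqref{Loj} fails, if there are any, and the partially nondegenerate singularities of \cite{SWX}.

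The proof rests on a convergence theorem that tolerates non-analytic, non-gradient errors (Theorem \ref{thm:core}). That theorem also shows that analyticity enters Conjecture \ref{conj} only through \eqref{Loj}.

\begin{thm}\label{thm:Ck}
Let $f$ be a function on a smooth Riemannian manifold that satisfies \eqref{Loj} near $p$. Suppose $f$ lies in the H\"older class $C^q$ for some real $q>2\theta/(1-\theta)$. Then every non-constant gradient flow line with $p$ as a limit point has finite total curvature, and its unit tangents converge.
\end{thm}

For $\theta=1/2$ the bound on $q$ is sharp (Remark \ref{rmk:sharp}).

For the last result, consider sections $\phi$ of a Euclidean vector bundle over a closed manifold and a functional $\mathcal E(\phi)=\int \mathcal F(x,\phi,\n\phi)$. We assume that $\mathcal F$ is smooth and, near the zero section, uniformly convex in $\n\phi$. Let $-\mathcal M$ be the $L^2$ gradient of $\mathcal E$, and suppose $\mathcal M(0)=0$. Let $B(x,\phi,\n\phi)$ be a smooth, symmetric, positive endomorphism that equals the identity at the zero section.

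\begin{thm}\label{thm:PDE}
Let $\phi$ solve $B\,\partial_t\phi=\mathcal M(\phi)$ and converge smoothly to $0$ without being eventually constant. Suppose that, for some $\theta\in[1/2,1)$,
\[
|\mathcal E(\phi)-\mathcal E(0)|^\theta\le C\|\mathcal M(\phi)\|_{L^2}
\]
along the solution. Then $\partial_t\phi/\|\partial_t\phi\|_{L^2}$ converges in $C^\infty$.
\end{thm}

By Simon \cite{Si}, the inequality is automatic when $\mathcal F$ is analytic in $(\phi,\n\phi)$. In particular, the theorem applies to a rescaled mean curvature flow that converges to a closed shrinker.

\subsection{Previous results and proof ideas}
Choi--Hung \cite{CH} proved the convergence of secants for analytic evolution equations by reducing to a perturbed gradient flow. Theorem \ref{thm:PDE} follows their strategy and reaches the tangents. Daniilidis--Haddou--Ley \cite{DHL} showed that \eqref{Loj} does not control even the secants if there is too little smoothness.

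Degenerate neckpinches were constructed by Angenent--Vel\'azquez \cite{AV}, whose picture of an outer region matched to a tip guides Section \ref{sec:arv}. Leading asymptotics and non-concentration estimates at degenerate singularities are in \cite{SWX}. High order expansions near cylinders, and the classification of limit flows, are due to Bamler--Lai \cite{BL1,BL2}. Degenerate singularities can be perturbed away \cite{DHS}, whereas here the flow is fixed.

Theorem \ref{thm:core} is proved by induction on the dimension of a subanalytic set that the curve follows closely. Around this set we build coordinates in which the transverse motion is again a gradient flow, up to integrable errors. We borrow control functions from \cite{KMP} and the comparison with a curve of least gradient from \cite{DK}. Lemma \ref{lem:par}(1) is a many-parameter relative of an estimate in \cite{DD}.

For the arrival time, a flow line follows the gradient of a polynomial $F$ only approximately, and the expansion of $u$ contains logarithms. The key point is that the flow near a tip is almost symmetric under the reflection that fixes $\n F$. This bounds the error in terms of $|\n F|^2+|\n^2F\,\n F|$, which is the kind of error Theorem \ref{thm:core} allows.

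Section \ref{sec:pre} collects preliminary facts. Section \ref{sec:grad} treats perturbed gradient flows and proves Theorem \ref{thm:Ck}. Sections \ref{sec:arv} and \ref{sec:PDE} prove Theorems \ref{thm:main} and \ref{thm:PDE}. We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ if also $B\lesssim A$.

\section{\bf Preliminary facts}\label{sec:pre}

\subsection{Definable functions}
\emph{Definable} means globally subanalytic. We use the standard properties of this class \cite{DM}: closure under first order definitions, definable choice, and analytic cell decomposition. Frontiers have smaller dimension. Every definable set is a finite union of analytic graphs with bounded differential over open subsets of coordinate planes.

\begin{lemma}\label{lem:def}
(1) For a definable function $v(w,x)$ with $x\in\R$, there are finitely many definable functions $c_j(w)$ such that $\min_j|x-c_j(w)|\,|\partial_xv|\le C|v|$ off their graphs.

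(2) Let $Z$ be a graph as above, of dimension $d\ge1$, and let $v$ be definable on $Z$. There is a closed definable set $Z^-\subset\overline Z$ of dimension less than $d$, containing $\overline Z\setminus Z$, off which $v$ is analytic and $|\n v|\le C|v|/\dist(\cdot,Z^-)$.
\end{lemma}

\begin{proof}
The preparation theorem \cite{LR} gives finitely many cells on each of which a definable function equals $A(w)|x-c(w)|^q$ times a factor between two positive constants. Apply it to $v$ and $\partial_xv$, and let the $c_j$ list all centers, cell walls and non-smooth points. Put $D=\min_j|x-c_j|$. On $[x-D/2,x+D/2]$ both functions keep their signs and vary by bounded factors. The mean value theorem gives (1).

For (2), apply (1) in each coordinate of the domain of the graph. Lengths on the graph and in its domain are comparable.
\end{proof}

\subsection{Mean convex flows}
We use the following facts near a singularity $p$.

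\smallskip\noindent
(M1) The function $u$ is $C^{1,1}$. Where $\n u\neq0$, it is smooth and $|\n^ju|\le C_j|\n u|^{2-j}$ for $j\geq2$ \cite{CM16,HK}.

\smallskip\noindent
(M2) Suppose $X_i\to p$, $\lambda_i\to0$ and $|\n u(X_i)|\lesssim\lambda_i$. Then a subsequence of $\lambda_i^{-2}(u(X_i+\lambda_i\,\cdot)-u(X_i))$ converges in $C^1_{\rm loc}$, and smoothly off the critical set of the limit. The limit is the arrival time of a convex ancient flow \cite{W03,W15,HK}. It is concave \cite[Proposition 3.2]{BLL}.

\smallskip\noindent
(M3) If the blow-down of this limit is a round cylinder, then the limit is rotationally symmetric about a translate of the axis of that cylinder \cite[Theorem 1.2]{BL2}.

\section{\bf Perturbed gradient flows}\label{sec:grad}

Fix a $C^1$ curve $\gamma\colon[0,\infty)\to\R^n\setminus\{0\}$ that converges to $0$. A \emph{scale} is a definable $1$-Lipschitz function $\delta\ge0$ on $\R^n$ with $\delta(0)=0$. A map $\varphi$ is \emph{$\delta$-regular} if it is bounded, definable and locally Lipschitz on a definable open set containing a tail of $\gamma$, and $\delta|\n\varphi|\le C$ there. It \emph{has finite variation} if $\varphi\circ\gamma$ has finite length near $t=\infty$.

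\begin{thm}\label{thm:core}
Let $f$ be analytic near $0$, and suppose $\int_0^\infty|\gamma|^\alpha dt<\infty$ for some rational $\alpha>0$. Let $\delta_0$ be a scale that is positive along $\gamma$, and let $\varphi_0$ be a $\delta_0$-regular $C^1$ map. If
\begin{equation}\label{err}
|\gamma'-\n f(\gamma)|\le\delta_0(\gamma)\big(o(1)\,|(\varphi_0\circ\gamma)'|+C|\gamma|^\alpha\big)\quad\text{as }t\to\infty,
\end{equation}
then every $\delta_0$-regular map has finite variation.
\end{thm}

\subsection{Fibered systems}
A \emph{base} is a definable Riemannian manifold $W$ of positive dimension, together with an ultrafilter of its definable subsets, such that:

\smallskip\noindent
(B) Every definable function $v$ is analytic and satisfies $|dv|\le C|v|$ on some open member of the ultrafilter.

\smallskip\noindent
A statement holds \emph{eventually} if it holds over some member. In this subsection, limits and $o(1)$ refer to the ultrafilter, and all estimates are meant to hold eventually. Each definable function has an eventual sign and a limit in $[-\infty,\infty]$. The letter $\psi$ always denotes a bounded definable map from $W$ to a Euclidean space. Applying (B) to $\psi-\lim\psi$ gives
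\begin{equation}\label{dpsi}
|d\psi|=o(1).
\end{equation}

Let $\Xi$ be a closed Euclidean ball or a unit sphere, and let $G$ be a definable $C^1$ function on $W\times\Xi$. Let $a$ and $e$ be positive definable functions on $W$ with $a\to\infty$. Consider a family of compact $C^1$ arcs $(w(t),\xi(t))$ that is closed under restriction, and put
\[
s=a|\n_\xi G|,\qquad \tau_\psi=|d\psi(w')|+e.
\]
These data form a \emph{fibered system} if, for some $\psi_0$, all arcs eventually satisfy
\begin{equation}\label{sys}
|\xi'-a\n_\xi G|\le o(1)s+C\tau_{\psi_0},\qquad |w'-a\n_wG|\le C(s+\tau_{\psi_0}).
\end{equation}
We include $\psi_0$ among the components of every $\psi$. To \emph{enlarge} $\psi$ is to add components.

\begin{lemma}\label{lem:par}
(1) Let $\Phi$ be bounded, definable and $C^1$ on a definable open subset of $W\times\Xi$. There is $\psi$ with $|d_w\Phi(V)|\le(1+|\n_\xi\Phi|)\,|d\psi(V)|$ for all $V\in TW$.

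(2) For every definable $v$ on $W$, we have $|d_w(G-v)|\lesssim|G-v|+|\n_\xi G|$.
\end{lemma}

\begin{proof}
(1) Let $A_w$ be the set of covectors $d_w\Phi/(1+|\n_\xi\Phi|)$ over $w$. By the chain rule, the covector $\omega$ belonging to a definable selection $\xi(w)$ satisfies
\[
|\omega(V)|\le|d(\Phi(w,\xi(w)))(V)|+|d\xi(V)|.
\]
By \eqref{dpsi} and definable choice, $A_w$ is eventually bounded. Choose definably a basis of its span, consisting of elements of $A_w$, whose volume is at least half the supremum of such volumes. By Cramer's rule, every element of $A_w$ has coefficients of size at most $2$ in this basis. The displayed inequality for the basis elements gives $\psi$.

(2) Along a definable selection $\xi(w)$, the inequality follows from \eqref{dpsi} and from (B) applied to $G(w,\xi(w))-v(w)$. Choose $\xi(w)$ so that the ratio of the two sides is at least the smaller of $a$ and half its supremum over the fiber. Since $a\to\infty$, the supremum is bounded.
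\end{proof}

If $\Phi$ is only locally Lipschitz but $|\n_\xi\Phi|\le C$, then (1) holds almost everywhere. By mollification,
\begin{equation}\label{Lip}
|\Phi'|\lesssim|\xi'|+\tau_\psi
\end{equation}
along arcs in the interior of its domain.

For a definable function $v$, put $k_{\psi,v}=a|d\psi(\n v)|+e$. By Lemma \ref{lem:par}(2) and \eqref{sys},
\begin{equation}\label{wv}
|w'-a\n v|\lesssim s+a|G-v|+\tau_{\psi_0}.
\end{equation}
With \eqref{dpsi}, this compares $\tau_\psi$ with a function of $w$ alone:
\begin{equation}\label{tk}
\tau_\psi\le2k_{\psi,v}+o(1)(s+a|G-v|),\qquad k_{\psi,v}\le2\tau_\psi+o(1)(s+a|G-v|).
\end{equation}

\begin{lemma}\label{lem:len}
There are finitely many definable functions $c_j$ on $W$ with $\min_j a|G-c_j|\lesssim s$. Moreover, there is $\psi$ such that every arc over a suitable member satisfies $\int s\,dt\le C+C\int\tau_\psi\,dt$.
\end{lemma}

\begin{proof}
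Choose definably a point $T(w,x)$ that minimizes $|\n_\xi G|$ on $\{G(w,\cdot)=x\}$, and put $T=0$ if this set is empty. Take the $c_j$ from Lemma \ref{lem:def}(1) for the components of $T$. Enlarge the list so that it contains the endpoints of the range of $G(w,\cdot)$, and so that each component $T_i$ is analytic, and monotone in $x$, between consecutive $c_j$. Differentiating $G(w,T)=x$ gives
\[
|\n_\xi G|\,|\partial_xT(w,G)|\ge1
\]
wherever $G$ differs from all $c_j$. Since $T$ is bounded, the first claim follows.

By piecewise monotonicity, $\ell(w,x)=\sum_i\int_{-\infty}^x|\partial_xT_i|$ is bounded and definable. The function $\Phi=\ell(w,G)$ has $|\n_\xi\Phi|\ge1$ wherever $G$ differs from all $c_j$. Take $\psi$ from Lemma \ref{lem:par}(1) for $\Phi$. Put $k_j=k_{\psi,c_j}$ and fix a large constant $\Lambda$.

\smallskip\noindent\textbf{Part 1:} The region where $a|G-c_j|\ge\Lambda k_j$ for all $j$.

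Apply \eqref{tk} with the nearest $c_j$. This gives $\tau_\psi\le(C/\Lambda+o(1))s$, and so
\[
\Phi'\ge|\n_\xi\Phi|\,(s-o(1)s-C\tau_\psi)\ge s/2.
\]
The values of $G$ in this region form finitely many intervals $[p(w),q(w)]$ with definable endpoints. For each interval, truncate $G$ to $[p,q]$ and compose with $2\ell$. The resulting bounded function has derivative at least $s$ when $G\in[p,q]$. Otherwise it agrees with a bounded definable function of $w$.

\smallskip\noindent\textbf{Part 2:} The region where $\Psi=a(G-c_j)/k_j$ lies in $[-\Lambda,\Lambda]$.

Enlarge $\psi$ to $\td\psi$ using Lemma \ref{lem:par}(1) for $\Psi$ on $\{|\Psi|<2\Lambda\}$. Put $\td k=k_{\td\psi,c_j}$, $\td\tau=\tau_{\td\psi}$ and $\beta=k_j/\td k\le1$. In this region, \eqref{tk} gives $\td\tau\le3\td k+o(1)s$ and $\td k\le3\td\tau+o(1)s$. Since $\beta|\n_\xi\Psi|=s/\td k$,
\[
\beta\Psi'\ge\frac{s}{\td k}\Big(\frac s2-C\td k\Big)-\td\tau\ge2s-C\td k-\td\tau\ge s-C\td\tau.
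\]
Truncate $\Psi$ to $[-\Lambda,\Lambda]$ and multiply by $\beta$, which is a bounded definable function of $w$.

\smallskip
Add all the functions from the two parts. The sum is bounded. After a last enlargement of $\psi$, its derivative is at least $s-C\tau_\psi$ almost everywhere.
\end{proof}

Two definable functions $v\ne v'$ are \emph{separated} if $k_{\psi,v}=o(a|v-v'|)$ for every $\psi$. This relation is symmetric, by (B) and \eqref{dpsi}. Choose a maximal pairwise separated subfamily $v_1<\dots<v_N$ of the $c_j$. Each $c_j$ satisfies $a|c_j-v_i|\lesssim k_{\psi,c_j}$ for some $i$ and $\psi$. Apply \eqref{tk} with the $c_j$ nearest to $G$, and then Lemma \ref{lem:par}(2) and \eqref{wv}. For a suitable $\psi$, the $v_i$ nearest to $G$ then satisfies
\begin{equation}\label{near}
a|G-v_i|+a|d_w(G-v_i)|+|w'-a\n v_i|\lesssim s+\tau_\psi .
\end{equation}

\begin{lemma}\label{lem:bar}
Let $v<v'$ be separated, and put $\Psi=(G-v)/(v'-v)$. Let $J$ be a compact interval that contains none of the limits of $(v_i-v)/(v'-v)$. Then eventually $\Psi'>0$ whenever $\Psi\in J$.
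\end{lemma}

\begin{proof}
Put $\Delta=v'-v$. Enlarge $\psi$ using Lemma \ref{lem:par}(1) for $\Psi$ near $J$. When $\Psi\in J$, \eqref{near} gives $a\Delta\lesssim s+\tau_\psi$, while \eqref{tk} gives $\tau_\psi=o(s+a\Delta)$. Hence $\tau_\psi=o(s)$ and $|\n_\xi\Psi|=s/(a\Delta)\gtrsim1$. It follows that $\Psi'\ge|\n_\xi\Psi|(s-o(s))>0$.
\end{proof}

\begin{prop}\label{prop:fib}
Every arc over a suitable member splits into at most $N$ subarcs, on each of which \eqref{near} holds with a fixed $i$. For every $\psi$, the arcs over a suitable member satisfy
\[
\int(|\xi'|+s+\tau_\psi)\,dt\le C+C\int e\,dt.
\]
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:bar} to consecutive $v_i$ with $J=\{1/2\}$. It shows that the index of the nearest $v_i$ does not decrease, which is the first claim.

We may assume that $\psi$ is large enough for \eqref{near} and Lemma \ref{lem:len}. For each component $\psi^l$, the function $d\psi^l(\n v_i)$ has an eventual sign $\sigma$. On the subarc with index $i$,
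\[
|(\psi^l)'|\le\sigma(\psi^l)'+2|d\psi^l|\,|w'-a\n v_i|\le\sigma(\psi^l)'+o(1)(s+\tau_\psi).
\]
Thus $\int\tau_\psi\le C+\int e+o(1)\int(s+\tau_\psi)$. Combine this with Lemma \ref{lem:len} and \eqref{sys}.
\end{proof}

\subsection{The induction}
The \emph{dimension} of a scale $\delta$ is the least dimension of a definable set $Z$ with $\liminf_{t\to\infty}\dist(\gamma,Z)/\delta(\gamma)<\infty$. We prove by induction on this dimension that $\delta$-regular maps have finite variation whenever $\delta\ge\delta_0$ on a tail of $\gamma$. This gives Theorem \ref{thm:core}.

Let $\delta$ have dimension $d$. We can take $Z$ to be a single graph as in Lemma \ref{lem:def}, and then $0\in\overline Z$. Write $r=\dist(\cdot,Z)$. If $d=0$, we take $Z=\{0\}$ and put $\rho=1$.

If $d\ge1$, then $\rho$ denotes the distance to a closed definable set $Z^-\subset\overline Z$ of smaller dimension that contains $0$ and $\overline Z\setminus Z$. We enlarge $Z^-$ whenever convenient. By the minimality of $d$, we have $\delta/\rho\to0$ along $\gamma$, and the induction hypothesis applies to the scale $\rho$. The function $r/\rho$ is $\rho$-regular and has lower limit $0$. So, in every case,
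\begin{equation}\label{rrho}
(r+\delta)/\rho\to0\quad\text{along }\gamma.
\end{equation}

If $d=n$, then $\gamma$ eventually lies in $Z$. Every bounded definable map on $Z$ is $\rho$-regular for some $\rho$, by Lemma \ref{lem:def}(2), and we are done. So assume $m=n-d\ge1$.

Choose a definable orthonormal normal frame $\mathsf N$ on $Z$. We may assume $|d\mathsf N|\lesssim1/\rho$. On $\{r<c\rho\}$, the nearest point projection gives coordinates $x=b+\mathsf N(b)y$, with $y\in\R^m$ and $|y|=r$. Put $h_0=\delta|_Z$.

\begin{claim}\label{claim}
Every map that is regular with $r+h_0(b)$ in place of the scale has finite variation.
\end{claim}

The claim completes the induction. Indeed, it applies to $\delta/(r+h_0)\le1$. This function has positive upper limit, because $h_0\le\delta+r$ and $\liminf r/\delta<\infty$. Hence $\delta\asymp r+h_0$ along $\gamma$, and the claim then applies to every $\delta$-regular map.

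We first rewrite the equation. Put $\mathsf F(b,y)=f(x)$. For the product metric on $Z\times\R^m$,
\begin{equation}\label{fermi}
(b,y)'=\n\mathsf F+E,\qquad|E|\lesssim r|d\mathsf N(b')|+|\gamma'-\n f|+\rho^{-1}|y\wedge\n_y\mathsf F|.
\end{equation}
To see this, note that $b'+\mathsf Ny'=\n f$ up to the first two error terms, and that $\n_y\mathsf F=\mathsf N^T\n f$. Up to the same errors, a unit tangent vector $V$ satisfies
\[
d_b\mathsf F(V)=\pair{b',V}+\pair{b',d\mathsf N(V)y}+\pair{\n_y\mathsf F,\mathsf N^Td\mathsf N(V)y}.
\]
The second term equals $\pair{V,d\mathsf N(b')y}$ by the symmetry of the second fundamental form. In the third, $\mathsf N^Td\mathsf N(V)$ is antisymmetric. This proves \eqref{fermi}.

By \eqref{rrho}, the curve $b(t)$ eventually avoids each definable set of smaller dimension. So the definable subsets of $Z$ that contain a tail of $b(t)$ form an ultrafilter, and each definable function on $Z$ has a limit along $b(t)$. Call a positive definable function $h$ on $Z$ \emph{small} if $h/\rho\to0$ for every $\rho$. Small functions exist only if $d\geq1$.

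\subsection{Balls of radius $h$}
Let $h$ be small. Rescaling $y$ by $h(b)$ would create a radial drift that need not be integrable. We remove it by bending the fibers.

For $w\in Z$ and $0\le r\le c\rho(w)$, let $b=b(w,r)$ be the point of $Z$ near $w$ with
\begin{equation}\label{bend}
\pair{b-w,V}=-\big(|b-w|^2+r^2\big)\frac{dh(V)}{2h(w)}\quad\text{for all }V\in T_wZ.
\end{equation}
Lemma \ref{lem:def}(2) gives $|\n^j\log h|\lesssim\rho^{-j}$ for $j=1,2$. By the implicit function theorem at scale $\rho$, the map $b$ is definable and analytic in $(w,r^2)$, with
\[
|b-w|\lesssim r^2/\rho,\qquad|\partial_rb|+|d_wb-\mathrm{id}|\lesssim r/\rho.
\]
Thus $w$ and $z=y/h(w)$ are coordinates on $\{r<c\rho\}$, after decreasing $c$. The curves $w(t)$ and $b(t)$ define the same ultrafilter, and $h(w)/h(b)\to1$.

\begin{lemma}\label{lem:ball}
Give $Z$ the metric $|dw|/h$, and fix $R$. The late arcs of $\gamma$ in $\{|z|\le R\}$ form a fibered system with $\xi=z$, $G=f$, $a=h^{-2}$ and $e=|w|^\alpha$, provided $h_0\lesssim h$.
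\end{lemma}

\begin{proof}
Property (B) follows from Lemma \ref{lem:def}(2). Write $(b,y)=(w,0)+hS(w,z)$, where $S=((b-w)/h,z)$. The map $S$ is bounded, and $\partial_zS=(o(1),\mathrm{id})$. Also $\partial_z(\mathsf N\circ b)=o(1)$. Choose $\psi_0$ by Lemma \ref{lem:par}(1) for $S$, $\mathsf N\circ b$ and $\varphi_0$, and write $\tau=\tau_{\psi_0}$.

We have $\delta_0\le r+h_0\lesssim h$ and $|\n_z\varphi_0|\lesssim h/\delta_0$. Hence $\delta_0|\varphi_0'|\lesssim h(|z'|+\tau)$. Rotating $z$ rotates $y$ and fixes $b$, so $|y\wedge\n_y\mathsf F|=|z\wedge\n_zG|\lesssim h^2s$. Now \eqref{err} and \eqref{fermi} give
\begin{equation}\label{Eh}
|E|/h\le C\tau+o(1)(|z'|+s).
\end{equation}

Put $\mathsf H(V)=V+dh(V)S$. Equation \eqref{bend} reads $\pair{S,V}+\frac12|S|^2dh(V)=0$. This identity and its derivatives in $z$ and in $w$ give, respectively,
\begin{gather*}
\pair{\mathsf HV,\mathsf HV'}=\pair{V,V'},\qquad\pair{\partial_zS,\mathsf HV}=0,\\
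\pair{d_wS(V'),\mathsf HV}=\pair{d_wS(V),\mathsf HV'}.
\end{gather*}
The last formula uses the symmetry of $\n^2h$ and of the second fundamental form. Now pair
\[
\n\mathsf F=\mathsf Hw'+h\,d_wS(w')+h\,\partial_zS\,z'-E
\]
with $h\,\partial_zS$ and with $\mathsf HV+h\,d_wS(V)$. With Euclidean norms, the results are
\begin{align*}
h^{-2}\n_zG&=z'+o(1)|z'|+O(\tau+|E|/h),\\
d_wG(V)&=\pair{w',V}+O(h\tau+h|z'|+|E|)\,|V|.
\end{align*}
Together with \eqref{Eh}, these give \eqref{sys}.
\end{proof}

Let $\mathcal O$ be the set of positive definable functions $h$ on $Z$ with $r+h_0\lesssim h(b)$ along $\gamma$. Let $\mathcal L$ consist of the other nonnegative definable functions. We identify functions that agree eventually. Every $\rho$ lies in $\mathcal O$, and $h_1/h_2\to0$ for $h_1\in\mathcal L$ and $h_2\in\mathcal O$.

Suppose that $(r+h_0)/h$ does not tend to zero for some $h\in\mathcal O$. Then $h$ is small by \eqref{rrho}, and a tail of $\gamma$ stays in a ball $\{|z|<R\}$. By Proposition \ref{prop:fib}, the functions $|z'|$ and $\tau_\psi$ are integrable for every $\psi$. In particular $z$ converges, so $r+h_0\asymp h$. Claim \ref{claim} now follows from \eqref{Lip}.

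\subsection{Annuli}
It remains to prove Claim \ref{claim} when $(r+h_0)/h\to0$ for every $h\in\mathcal O$. Then $h_0\in\mathcal L$, and $\limsup r/h=\infty$ for every positive $h\in\mathcal L$.

An \emph{annulus} is a set $\{(b,r):h_1(b)<r<h_2(b)\}$, where $h_1\in\mathcal L$, $h_2\in\mathcal O$, and $b$ ranges over a member of the ultrafilter on $Z$. Give $Z\times(0,\infty)$ the metric $(|db|^2+dr^2)/r^2$.

Over a member, a lower dimensional definable subset of $Z\times(0,\infty)$ lies in finitely many graphs $r=c_j(b)$, with $|\n c_j|\lesssim c_j/\rho$. On a suitable annulus, $r/\rho$ is small and each ratio $r/c_j$ lies outside $[1/4,4]$. The subset is then at Euclidean distance at least $r/4$. Since annuli can be taken connected, they generate an ultrafilter. It satisfies (B) by Lemma \ref{lem:def}(2).

Over this base, the late arcs of $\gamma$ form a fibered system with
\[
\xi=y/r\in S^{m-1},\qquad G=f,\qquad a=r^{-2},\qquad e=(|b|+r)^\alpha.
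\]
Indeed, $|y\wedge\n_y\mathsf F|=r^2s$. So the proof of \eqref{Eh} works on annuli with $h_1\geq h_0$, with $r$ and $\xi$ in place of $h$ and $z$. Then \eqref{sys} is immediate from \eqref{fermi}.

\begin{lemma}\label{lem:esc}
For every positive $h\in\mathcal L$, we have $r/h\to\infty$ along $\gamma$.
\end{lemma}

Given the lemma, each annulus contains a tail of the curve. Proposition \ref{prop:fib} and \eqref{Lip} then prove Claim \ref{claim}, and with it Theorem \ref{thm:core}.

\begin{proof}[Proof of Lemma \ref{lem:esc}]
Suppose not. The failure persists when $h$ is increased within $\mathcal L$. We will find a level that $\gamma$ must cross infinitely often, although it can cross it in only one direction.

\smallskip\noindent\textbf{Step 1:} Choices.

Let $v_1<\dots<v_N$ and $\psi$ be as in \eqref{near} for the annular system, and put $q=s+\tau_\psi$. For each pair $i\ne j$, choose an interval $J_{ij}\subset(1/3,2/3)$ of positive length to which Lemma \ref{lem:bar} applies. Fix an annulus $\mathcal A=\{h_1<r<h_2\}$, with $h_1\geq h_0$, and a constant $C_0$. We require that the following hold over $\mathcal A$:
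\begin{itemize}
\item Lemma \ref{lem:bar} for every $J_{ij}$, and the splitting in Proposition \ref{prop:fib};
\item \eqref{near} with constant $C_0$, and $\int q\le C_0$ on every arc;
\item $|d(v_i-v_j)|\le C_0|v_i-v_j|$ for all $i$ and $j$.
\end{itemize}

Increase $h$ so that $h\ge2h_1$ and $\liminf r/h<1/2$. Use the coordinates $(w,z)$ of $h$, and put $\lambda=|z|$. A tilde marks quantities of the system in Lemma \ref{lem:ball}. Regard the $v_i$ as functions of $(w,\lambda)$, and put
\[
U_i=r^{-2}\lambda\,\partial_\lambda v_i.
\]
The sign of $U_i$ changes only across finitely many definable graphs $\lambda=\lambda_l(w)$, and each $\lambda_l$ has a limit in $[0,\infty]$. Multiplying $h$ by a constant does not affect \eqref{bend}. So we may assume that, for every $R$, each $U_i$ eventually has one sign on the slab $\{1\le\lambda\le R\}$.

For every $\td\psi$ on $Z$, the map $x\mapsto\td\psi(w(x))$ is $\rho$-regular for some $\rho$. By the induction hypothesis, $\td\tau_{\td\psi}$ is integrable along a tail of $\gamma$.

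\smallskip\noindent\textbf{Step 2:} Crossing the slab.

The vector $\lambda\partial_\lambda$ has length at most $2$ in the annular metric. On a late subarc with index $i$ in the slab, \eqref{near} therefore gives
\[
|r^{-2}\lambda\partial_\lambda G-U_i|\le2C_0q,\qquad \td s\le C_R(|U_i|+q).
\]
The first inequality in \eqref{sys}, for the ball, then yields
\[
|(\log\lambda)'-U_i|\le\tfrac12|U_i|+3C_0q+C_R\td\tau_{\td\psi_0}.
\]

The curve crosses the slab infinitely often in both directions. Each crossing contains a subarc with a fixed index on which $\log\lambda$ advances by at least $N^{-1}\log R$. Put $\Lambda=8C_0^2$ and fix $R$ large in terms of $N$ and $C_0$. We obtain indices $i$ and $j$ with $U_i>0>U_j$ on the slab. Moreover, for each $l\in\{i,j\}$ there are arbitrarily late subarcs of index $l$ with $\int(|U_l|-\Lambda q)\ge1$.

For any $\td\psi$, the integrals of $\td\tau_{\td\psi}$ over these subarcs tend to zero. So the subarcs contain a sequence of times at which
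\begin{equation}\label{times}
|U_l|\ge\Lambda q,\qquad\td\tau_{\td\psi}=o(|U_l|).
\end{equation}

\smallskip\noindent\textbf{Step 3:} The contradiction.

Put $\Delta=|v_i-v_j|$ and $\Psi=(G-\min(v_i,v_j))/\Delta$. On the slab,
\[
|U_i|+|U_j|=|U_i-U_j|\le2C_0r^{-2}\Delta.
\]
At the times \eqref{times}, we get $|G-v_l|\le C_0r^2q\le\Delta/4$. Thus both $\Psi\le1/4$ and $\Psi\ge3/4$ occur in the slab at arbitrarily late times.

Put $\td v_l=v_l(w,1)$, and define $\td\Delta$ and $\td\Psi$ from these functions. On the slab, $\Delta\asymp\td\Delta$, and integrating $U_i$ gives $|v_i-\td v_i|\lesssim\td\Delta$. At the times \eqref{times} with $l=i$, it follows that
\[
\td s+\td a|G-\td v_i|\lesssim\td a\td\Delta,\qquad\td\tau_{\td\psi}=o(\td a\td\Delta).
\]
By \eqref{tk}, the ratio $\td k_{\td\psi,\td v_i}/(\td a\td\Delta)$ tends to zero along these times. It is a definable function of $w$, so its limit is zero. Since $\td\psi$ was arbitrary, $\td v_i$ and $\td v_j$ are separated for the ball.

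Lemma \ref{lem:bar} for the ball now gives a value $c\in J_{ij}$ such that, at late times with $\lambda\le R$, we have $\td\Psi'>0$ whenever $\td\Psi=c$. Consider the function equal to $\td\Psi$ for $\lambda\le1$ and to $\Psi$ for $\lambda\ge1$. It is continuous along a tail of $\gamma$. The part of this tail with $\lambda\geq1$ lies over $\mathcal A$, because $r/h_2\to0$. So the function can cross the level $c$ only upward. This contradicts the first paragraph of this step.
\end{proof}

\subsection{Uniqueness of limit tangents}
We record two consequences of Theorem \ref{thm:core}. The first is designed for the arrival time.

\begin{prop}\label{prop:tip}
Let $f$ be analytic with $f=O(|x|^3)$. Suppose that, along $\gamma$, we have $|\n f|\gtrsim|\gamma|^L$ for a positive integer $L$, and
\[
|\gamma'-\n f|\lesssim|\gamma|^{-1/2}\big(|\n f|^2+|\n^2f\,\n f|\big).
\]
Then $\nu=\n f/|\n f|$ converges along $\gamma$.
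\end{prop}

\begin{proof}
The function $|\n f|/|x|$ is Lipschitz near $0$, so a multiple of it extends to a scale $\delta_0$. The map $\varphi_0=(x,\nu,|\n f|^{1/(4L)})$ is $\delta_0$-regular.

Since $|\n^2f|\lesssim|x|$, the error $E=\gamma'-\n f$ is $o(|\n f|)$. Hence $|\gamma|^{2L}\lesssim(f\circ\gamma)'$ is integrable. Also $|\n^2f\,\n f|\le|(\n f\circ\gamma)'|+C|\gamma||E|$. Absorbing the last term gives
\[
|E|\lesssim\delta_0|\gamma|^{1/2}\big(|\gamma'|+|\nu'|+|(\log|\n f|)'|\big)\lesssim\delta_0|\gamma|^{1/4}|(\varphi_0\circ\gamma)'|.
\]
By Theorem \ref{thm:core}, $\varphi_0$ has finite variation.
\end{proof}

\begin{prop}\label{prop:Ck}
Let $\beta\ge1$ and $q>2\beta$. Let $f$ be $C^q$ and let $g$ be a smooth metric near $0$. Suppose that a $C^1$ curve $\gamma\to0$ has finite remaining length $\ell(t)$, and
\[
|\gamma'|\gtrsim\ell^\beta>0,\qquad|\gamma'-\n_gf|\lesssim|\gamma|^{q-1}.
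\]
Then its unit tangents converge. If $\gamma'=\n_gf$, it has finite total curvature.
\end{prop}

\begin{proof}
Embed a neighborhood of $0$ isometrically in a Euclidean space by Nash's theorem, and extend $f$ constantly along normals. This reduces us to the Euclidean metric. Finite length forces $\n f(0)=0$, so $\gamma$ never vanishes.

Choose rational numbers $\beta'\ge\beta$ and $\alpha>\beta-1$ with $\alpha+\beta'\le q-1$. Since $|\gamma|\le\ell$, we have $\int|\gamma|^\alpha dt\lesssim\int_0^{\ell(0)}\ell^{\alpha-\beta}d\ell<\infty$.

A Taylor polynomial $P$ of $f$ satisfies $|\gamma'-\n P|\lesssim|\gamma|^{q-1}=o(|\gamma'|)$. Hence $|\n P|\gtrsim|\gamma|^\beta$ along a tail. Apply Theorem \ref{thm:core} to $P$, with $\varphi_0=0$ and $\delta_0=c|x|^{\beta'}$ near $0$. The map $\varphi=\n P/|\n P|$ is $\delta_0$-regular on $\{|\n P|>c|x|^{\beta'}\}$. So it has finite variation, and the tangents converge.

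If $\gamma'=\n f$, then the unit tangent $\nu$ satisfies $\nu'=(\n^2f\,\nu)^\perp$. This differs from $(\varphi\circ\gamma)'$ by $O(|\gamma|^{q-1-\beta})$, which is integrable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Ck}]
\L ojasiewicz's argument shows that the flow line converges to $p$, with
\begin{equation}\label{lenL}
\ell\lesssim|f-f(p)|^{1-\theta}\lesssim|\n f|^{(1-\theta)/\theta}.
\end{equation}
Apply Proposition \ref{prop:Ck} with $\beta=\theta/(1-\theta)$.
\end{proof}

\begin{remark}\label{rmk:sharp}
In polar coordinates $(r,\omega)$, put $\tau=-\log r$ and $f=-r^2(1+\tau^{-1/2}\cos(\omega-\log\tau))$. This function is $C^2$ and satisfies \eqref{Loj} with $\theta=1/2$. Its flow lines obey $d\omega/d\tau=(\frac12+o(1))\tau^{-1/2}\sin(\omega-\log\tau)$, so their secants do not converge.
\end{remark}

\section{\bf Mean convex flows with degenerate singularities}\label{sec:arv}

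The notation of Section \ref{sec:grad} is now released. Let $p=0$, $u(0)=0$ and $m=n-k$. Write $X=(x,z)\in\R^k\times\R^{m+1}$, so that the tangent flow has arrival time $u_0=-|z|^2/2m$. Degeneracy and interior estimates give $\kappa\in(0,1/(10m))$ such that, near $0$ and for all $j$,
\begin{equation}\label{wide}
|\n^j(u-u_0)|\le C_j|z|^{2-j+\kappa}\quad\text{on }\{|x|\le|z|^{1-\kappa}\}.
\end{equation}
All statements below concern points close to $0$.

\subsection{Approximate solutions}
The linearization of $\mathcal Q$ at $u_0$ is $\Delta_x+L_0$. In polar coordinates $z=\varrho\vartheta$,
\[
L_0=\varrho^{-2}(m\varrho\,\partial_\varrho+\Delta_\vartheta).
\]
A spherical harmonic $\mathsf Y$ of degree $l$ satisfies $L_0(\varrho^\lambda\mathsf Y)=m(\lambda-\lambda_l)\varrho^{\lambda-2}\mathsf Y$, where $\lambda_l=l(l+m-1)/m$. Note that $\lambda_0=0$, $\lambda_1=1$ and $\lambda_2=2+2/m$.

A set of \emph{data} consists of:
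\begin{itemize}
\item the graph $\Sigma$ of a polynomial map $z=Y(x)=O(|x|^2)$;
\item a polynomial $F(x)=O(|x|^3)$, regarded as a function on $\Sigma$;
\item finitely many polynomials $a_l(x)$, $l\ge2$, with values in the spherical harmonics of degree $l$.
\end{itemize}
We identify the normal spaces of $\Sigma$ with $\R^{m+1}$ by the Gram--Schmidt process. From now on, $X=b+\varrho\vartheta$ denotes Fermi coordinates, with $b\in\Sigma$ and $\vartheta$ a unit normal. Let $\II$ be the second fundamental form of $\Sigma$. We assign weights to the scale invariant tensors
\begin{equation}\label{tens}
\varrho^{j-2}\n^jF\ \ (j\ge1),\qquad\varrho^{j+1}\n^j\II,\qquad\varrho^{\lambda_l-2+j}\n^ja_l,
\end{equation}
namely $j$, $j+1$ and $l+j$. Let $\mathcal P_i$ be the space of $O(k)\times O(m+1)$-invariant polynomials in these tensors, $\vartheta$ and $\log\varrho$, of total weight $i$. We look for
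\begin{equation}\label{ansatz}
v=F(b)-\frac{\varrho^2}{2m}+\varrho^2\sum_{i=1}^JP_i,\qquad P_i\in\mathcal P_i.
\end{equation}

In Fermi coordinates, the Euclidean gradient is the sum of the vertical gradient and $(\mathrm{id}-\varrho\,\II_\vartheta)^{-1}$ times the horizontal gradient. Horizontal derivatives and factors of $\II$ raise the weight. Hence the part of $\mathcal Q(v)$ of weight $i$ is $L_0(\varrho^2P_i)$ plus an element of $\mathcal P_i$ determined by $P_1,\dots,P_{i-1}$.

We make this part vanish by decomposing into spherical harmonics. At a resonance $\lambda=\lambda_l$, we integrate in $\log\varrho$ with zero constant. At weight $l$, we also add the kernel element $\varrho^{\lambda_l-2}a_l(\vartheta)$ to $P_l$. This defines universal polynomials $P_i$.

The terms of the sum in \eqref{ansatz} that involve no tensor but $\n F$ are
\begin{equation}\label{pure}
c_1|\n F|^2\log\varrho+\sum_{j\ge2}c_j|\n F|^{2j}\varrho^{2-2j}.
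\end{equation}
Every tensor in \eqref{tens} other than $\n F/\varrho$ is $O(|X|^{2\kappa i})$, where $i$ is its weight. Such a factor absorbs all logarithms if $\varrho$ is at least a fixed power of $|X|$. After one differentiation, the logarithm in \eqref{pure} either disappears or acquires such a factor. So in this range, wherever $\eps_1=|\n F|/\varrho+|X|^\kappa$ is small, Taylor's theorem gives
\begin{equation}\label{approx}
|\mathcal Q(v)|\lesssim\eps_1^{J+1},\qquad|\n^j(v+\varrho^2/2m)|\le C_j\eps_1\varrho^{2-j}\quad(j\ge1).
\end{equation}

We compare level sets by the following standard estimate. Suppose two families of radial graphs are $C^2$-close to the shrinking cylinder, in the scale invariant sense, for $-R^2\le t\le t_1<0$ and $|x|\le DR$. Suppose the first moves by mean curvature and the second does so with relative error at most $\sigma$. Then their difference $\mathsf w$ satisfies
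\begin{equation}\label{MP}
|\mathsf w|\le C\Big(\frac{R^2}{|t|}\Big)^{C}\Big(\sup_{t=-R^2}|\mathsf w|+R\sigma+Re^{-cD^2}\Big)\quad\text{for }|x|\le R,
\end{equation}
with constants that depend only on $n$. Indeed, in the linear equation for $\mathsf w$, the coefficients of $\partial_x^2\mathsf w$, $\partial_x\mathsf w$ and $\mathsf w$ are $O(1)$, $O(|t|^{-1/2})$ and $O(|t|^{-1})$. Apply the maximum principle with time dependent multiples of $1$ and $e^{\pm cDx_i/R}$.

\subsection{Comparison with the arrival time}
Give a monomial $x^\alpha$ the \emph{degree} $|\alpha|$ in $F$, the degree $|\alpha|+1$ in $Y$, and the degree $|\alpha|+\lambda_l$ in $a_l$.

\begin{lemma}\label{lem:match}
There are formal series $F_p$, $Y_p$ and $a_{l,p}$ with the following property. For every $N$, if the data are truncations of these series at a sufficiently high degree and $J$ is sufficiently large, then
\[
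|u-v|\lesssim|X|^N\quad\text{on }\{|z|\ge|X|^{1+\kappa}\}.
\]
\end{lemma}

\begin{proof}
Put $t=-|z|^2/2m$. The equation $(\Delta_x+L_0)\mathsf w=0$ is then a heat equation, with homogeneous solutions
\begin{equation}\label{modes}
|z|^{\lambda_l}\,\mathsf Y(z/|z|)\,e^{t\Delta_x}x^\alpha
\end{equation}
of degree $|\alpha|+\lambda_l$. In self-similar variables, they give an eigenbasis of the Gaussian $L^2$ space of the cylinder. Those of degree greater than two correspond exactly to the monomials allowed in the data.

Adding a monomial of degree $\mu$ to the data changes $v$ by a nonzero multiple of the corresponding mode, up to an error
\begin{equation}\label{var}
O\big(|z|^{\mu+\kappa}(1+|x|/|z|)^C\big)
\end{equation}
in the region of \eqref{wide}, provided $J$ is large. To see this, rescale by $|z|$. A coefficient of degree $\mu'$ acquires the factor $|z|^{\mu'-2}\le|z|^{2\kappa}$. The rescaled $v$ depends smoothly on the coefficients, with bounds polynomial in $|x|/|z|$ and $\log|z|$. So, up to \eqref{var}, only the part of $v$ that is linear in the data matters. That part starts with $F+z\cdot Y/m+\sum|z|^{\lambda_l}a_l$. The recursion completes each of these terms, without resonance, to the mode \eqref{modes}. The same rescaling shows that $v$ satisfies \eqref{wide}.

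Let $\mathsf w$ be $u-v$, cut off at $|x|\asymp|z|^{1-\kappa}$. Suppose its Gaussian norm on the slices $|z|=\mathrm{const}$ is $O(|z|^\mu)$, with $\mu>2$. For zero data, this holds with $\mu=2+\kappa$. In self-similar variables, all derivatives of $\mathsf w$ are bounded by powers of $1+|x|/|z|$. Interpolation on unit cells therefore bounds the Gaussian norms of its first two scale invariant derivatives by $|z|^{\mu-\kappa/2}$.

By \eqref{wide} and \eqref{approx}, the Gaussian norm of $|z|^2(\Delta_x+L_0)\mathsf w$ is $O(|z|^{\mu+\kappa/2})$ for large $J$. The cutoff contributes less than any power. Now solve the ordinary differential equations for the eigenmodes. They show that $\mathsf w$ is a finite sum of modes with degrees in $[\mu,\mu+\kappa/3)$, plus a remainder of norm $O(|z|^{\mu+\kappa/3})$. We absorb these modes into the data by \eqref{var}. Increasing $J$ changes $v$ only at high order, so repeating this step defines the formal series and makes $\mu$ as large as we wish.

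Finally, let $|z|\ge|X|^{1+\kappa}$ and $R=2|X|$. By interpolation, the level sets of $u$ and $v$ at height $-R^2$ are $O(R^{\mu/3})$-close for $|x|\le DR$, where $D=c\sqrt{\mu|\log R|}$. Apply \eqref{MP} from this level to the level of $X$. The whole region involved lies in that of \eqref{wide}. We get $|u-v|(X)\lesssim R^{c\mu-C}$, with $c$ and $C$ in the exponent independent of $\mu$.
\end{proof}

Fix an integer $L\ge3$, and then a large integer $M>6L/\kappa$. Put
\[
\eps(X)=\frac{|\n F(b)|+|X|^L}{\varrho}+|X|^\kappa\Big(\frac{|X|}{\varrho}\Big)^{\kappa/(2L)}.
\]
When $\varrho\ge|X|^L$, the second term lies between $|X|^\kappa$ and $|X|^{\kappa/2}$. We fix the data and $J\geq M$ by Lemma \ref{lem:match}, with $N=\kappa M+5$.

\begin{prop}\label{prop:outer}
There is $\eps_0>0$ such that $|u-v|\le\eps^M\varrho^2$ on $\{\eps\le\eps_0\}$.
\end{prop}

\begin{proof}
Lemma \ref{lem:match} gives the estimate when $|z|\ge|X|^{1+\kappa}$. Let $X_*$ be any other point with $\eps_*=\eps(X_*)\le\eps_0$, so that $\varrho_*\lesssim|X_*|^{1+\kappa}$. Put $D=|\log\eps_*|$, and consider the region
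\[
|b-b_*|\le D\varrho_*,\qquad \varrho_*/4\le\varrho\le8\varrho_*.
\]
There $|X|/|X_*|=1+o(1)$, and $|\n F|$ varies by $O(|X_*|D\varrho_*)=o(\eps_*\varrho_*)$. Hence $\eps\asymp\eps_*$ in the region, and $\eps\le2^{-\kappa/(4L)}\eps_*$ in its outer part $\{\varrho\ge2\varrho_*\}$.

Assume that the estimate holds in the outer part. Rescale by $\varrho_*$ and subtract a constant from $u$ and $v$. By \eqref{approx}, $v$ is smoothly close to the arrival time of the cylinder with axis $T_{b_*}\Sigma$.

The same holds for $u$ on $\{|b-b_*|\le D\varrho_*/2,\ \varrho_*/2\le\varrho\le6\varrho_*\}$ if $\eps_0$ is small. Indeed, any limit in (M2) agrees with $u_0$ on a shell $\{3\le|z|\le7\}$. Being concave, it is independent of $x$. Inside the shell it is therefore the arrival time of a round sphere.

We may now apply \eqref{MP}, starting from the level of radius about $4\varrho_*$. It gives
\[
\varrho_*^{-2}|u-v|(X_*)\le C(n)\,2^{-\kappa M/(4L)}\eps_*^M+C\eps_*^{M+1}+Ce^{-cD^2}\le\eps_*^M,
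\]
if $M$ is large and then $\eps_0$ is small.

So a failure of the estimate at $X_*$ produces a failure at a point with at least twice the value of $\varrho$, with smaller $\eps$, and at distance $O(\varrho_*|\log|X_*||)$. Repeating this, we reach $\{|z|\ge|X|^{1+\kappa}\}$ within distance $o(|X_*|)$. That is a contradiction.
\end{proof}

Put $R_0(X)=\varrho+|\n F(b)|$, and let $\n^\top u$ be the component of $\n u$ in $T_b\Sigma$.

\begin{prop}\label{prop:inner}
As $X\to0$ with $R_0\ge|X|^L$, we have
\[
|\n u|\asymp R_0,\qquad\n^\top u=\n F(b)+o(R_0),\qquad|u-F(b)|\lesssim R_0^2|\log R_0|.
\]
For each $c>0$ there is $c'>0$ such that $\partial_\varrho u\le-c'\varrho$ if also $\varrho\ge cR_0$. If instead $R_0<|X|^L$, then $|\n u|\lesssim|X|^L$.
\end{prop}

\begin{proof}
Take a sequence of such points and rescale by $R_0$ about $b$. For a large fixed $K$, Proposition \ref{prop:outer} applies on compact subsets of $\{|z|\ge K\}$. With the $C^{1,1}$ bound, this gives $|\n u|\lesssim R_0$ and the estimate for $u-F$.

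Pass to a limit $u_\infty$ by (M2), and let $\beta=\lim\n F/R_0$. Of the correction terms in \eqref{ansatz}, only \eqref{pure} survives. Hence, uniformly in $x$,
\[
u_\infty=\beta\cdot x-|z|^2/2m+O(\log|z|)\quad\text{for }|z|\ge K.
\]
By concavity, $u_\infty-\beta\cdot x$ is independent of $x$. By (M3), it is radial in $z$. Its center is $z=0$, since the expansion has no term linear in $z$. It is concave, and by \eqref{arv} it is not constant on any ball. So its radial derivative is negative for $z\ne0$.

The limit of our points satisfies $|z|+|\beta|=1$. This proves the remaining claims for $R_0\geq|X|^L$. For the last statement, compare with a point over $b$ that has $\varrho=2|X|^L$, and use (M1).
\end{proof}

\subsection{Symmetry at the tip}
An error $o(R_0)$ is too large for Proposition \ref{prop:tip}. We improve it in the directions orthogonal to $\n F$.

\begin{prop}\label{prop:refl}
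Suppose that $r=|\n F(b)|$ satisfies $r\ge\varrho$ and $r\ge|X|^{L-1}$. Put $\nu=\n F(b)/r$, $Q=\n^2F(b)$ and $V=\nu^\perp\cap T_b\Sigma$. Then the component of $\n u(X)$ in $V$ is
\[
O\big(|X|^{-1/2}(r^2+r|Q\nu|)\big).
\]
\end{prop}

\begin{proof}
Use Euclidean coordinates $(x',z')\in T_b\Sigma\times N_b\Sigma$ centered at $b$. Let $\iota$ act as $-\mathrm{id}$ on $V$ and as $\mathrm{id}$ on $V^\perp$. It fixes $X$, and $u^*=u\circ\iota$ solves \eqref{arv}. Put
\[
\eta=|X|^{-1/20},\quad R=\eta r,\quad D=\eta^3r,\quad\omega=\eta^{10}(r^3+r^2|Q\nu|),
\]
and let $\mathcal C=\{|x'|\le3D,\ |z'|\le R\}$. Since $|Q|\lesssim|X|$ and $r\lesssim|X|^2$, the vector $\n F$ varies by $o(r)$ over $\mathcal C$. Proposition \ref{prop:inner} gives $r\lesssim|\n u|\lesssim R$ on $\mathcal C$.

\smallskip\noindent\textbf{Step 1:} On the side $\{|z'|=R\}$, we have $|u-u^*|\le\omega$.

There $\eps\lesssim|X|^{\kappa/2}$, so $|u-v|\le r^3$ by Proposition \ref{prop:outer} and the choice of $M$. In \eqref{ansatz}, make the following replacements:
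\begin{itemize}
\item replace the Fermi coordinates by $(x',z')$, which differ from them by $O(D^2)$;
\item replace $F$, $\n F$ and $\n^2F$ by $F(b)+r\nu\cdot x'+\frac12Q(x',x')$ and its derivatives;
\item replace each undifferentiated $a_l$ by its value at $b$;
\item replace all other tensors in \eqref{tens}, which are $O(R)$, by zero.
\end{itemize}
The total change is $O(D^3+RD^2|\log R|^C)=O(\eta^9r^3)$. Next, replace $Q$ by its restriction to $V\times V$, at a cost of $O(D^2|Q\nu|)$. The quadratic polynomial is now $\iota$-invariant. So is the whole expression, because the $P_i$ are $O(k)$-invariant. This proves Step 1.

Integrating in $z'$, we also get $|u-u^*|\le\omega+CR^2$ on all of $\mathcal C$.

\smallskip\noindent\textbf{Step 2:} On the ball $B_r(X)$, we have $|u-u^*|\le2\omega$.

Let $\mathsf L$ be the linearization of $\mathcal Q$ at $u$. Its leading coefficients are $a^{ij}=\delta_{ij}-u_iu_j/|\n u|^2$, and its first order coefficients are $O(1/|\n u|)$. Since $\mathsf Lu_i=0$ and $a^{ij}u_{ij}=-1$,
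\[
\mathsf L|\n u|=\frac{a^{ij}a^{kl}u_{ik}u_{jl}}{|\n u|}\ge\frac1{n|\n u|}.
\]
For a large constant $K$, put $g=\sqrt{R^2+|x'|^2}-K|\n u|-2D$. By (M1), on $\mathcal C$ we have
\[
\mathsf Lg\le-1/|\n u|,\qquad|\n g|\lesssim1,\qquad|\n^2g|\lesssim1/|\n u|.
\]
Let $\Phi(s)=rR\log(1+e^{cs/R})$. Then $0<\Phi'\le cr$ and $0<\Phi''\le c\Phi'/R$. For small $c$,
\[
\mathcal Q(u+\Phi(g))\le\Phi'(g)\Big(-\frac1{|\n u|}+\frac{Cc}R+\frac{Ccr}{|\n u|^2}\Big)<0.
\]
Hence $u^*-u-\Phi(g)$ has no interior maximum in $\mathcal C$.

This function is at most $\omega$ on $\{|z'|=R\}$. The same holds on $\{|x'|=3D\}$, where $\Phi(g)\gtrsim rD=\eta R^2$. On $B_r(X)$, we have $\Phi(g)\le rRe^{-c\eta^2}\le r^3$. So $u^*-u\le2\omega$ there, and composing with $\iota$ gives the opposite bound.

\smallskip\noindent\textbf{Step 3:} The gradient.

By Proposition \ref{prop:inner}, we have $\partial_\nu u=\partial_\nu u^*\asymp r$ at $X$. By (M1), the level sets of $u$ and $u^*$ near $X$ are graphs in the direction $\nu$, with uniform estimates at scale $r$. Both families move by mean curvature, and their difference is $O(\omega/r)$ by Step 2. The interior gradient estimate for linear parabolic equations shows that their unit normals at $X$ differ by $O(\omega/r^2)$. These normals are reflections of each other, so the component of $\n u(X)$ in $V$ is $O(\omega/r)$.
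\end{proof}

\subsection{Uniqueness of limit tangents}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) Parametrize the flow line by $\gamma'=\n u$ on $[0,\infty)$, and suppose $|\n u|\gtrsim|\gamma|^{L_0}$. Fix $L\geq L_0+3$. By Proposition \ref{prop:inner}, eventually $R_0\asymp|\n u|$ and $R_0\ge2|\gamma|^{L-1}$ along $\gamma$.

Put $\zeta=\varrho/R_0\in[0,1]$. Since $\n^2F\to0$, the derivative of $|\n F(b)|$ is $o(R_0)$. Also $\varrho'=\partial_\varrho u$. So, at late times, $\zeta'$ has a negative upper bound on each compact subinterval of $\{0<\zeta<1\}$. Hence $\zeta\to1$ or $\zeta\to0$.

\smallskip\noindent\textbf{Case 1:} $\zeta\to1$.

Then $\varrho'\le-c\varrho$ and $|\gamma'|\lesssim\varrho$. So $|\gamma|\lesssim\varrho\asymp|z|$, and $|z|$ decays exponentially. By \eqref{wide}, $\gamma'=(0,-z/m)+O(|z|^{1+\kappa})$. The derivative of $z/|z|$ is therefore integrable, and the unit tangents converge.

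\smallskip\noindent\textbf{Case 2:} $\zeta\to0$.

Then $|b|\asymp|\gamma|$, and $b'=\n^\top u+O(\varrho|\n u|)$. Propositions \ref{prop:inner} and \ref{prop:refl} give
\[
b'=\chi(t)\n F+O\big(|b|^{-1/2}(|\n F|^2+|\n^2F\,\n F|)\big),
\]
where $\chi$ is continuous and tends to $1$. Reparametrize so that $\chi=1$. Extend $F$ constantly along the normals of $\Sigma$ to an analytic function $f=O(|X|^3)$. By Proposition \ref{prop:tip}, $\n F/|\n F|$ converges along $b(t)$.

The limits in the proof of Proposition \ref{prop:inner} are radial in $z$, and here our points converge to $z=0$. Hence $\n u=\n F+o(|\n F|)$ along $\gamma$, and the unit tangents converge.

\smallskip
In both cases $\gamma$ has finite length, since it is bounded and has a limit tangent.

(2) \L ojasiewicz's argument applies to $C^{1,1}$ functions. So the flow line converges to $p$, and \eqref{lenL} gives the hypothesis of (1).

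(3) The Jacobian ideal of $F_p$ contains some power $L_0$ of the maximal ideal. By Nakayama's lemma, so does the Jacobian ideal of every sufficiently long truncation $F$. Hence $|\n F|\gtrsim|x|^{L_0}$ and $R_0\gtrsim|X|^{L_0}$. For $L>L_0$, Proposition \ref{prop:inner} applies in a full punctured neighborhood of $p$, so $p$ is isolated. The polynomial $F$ satisfies \eqref{Loj} with some $\theta\in(1/2,1)$. Therefore
\[
|u|\le|F|+CR_0^2|\log R_0|\lesssim R_0^{1/\theta}\lesssim|\n u|^{1/\theta}.\qedhere
\]
\end{proof}

\section{\bf General parabolic gradient flows}\label{sec:PDE}

\begin{proof}[Proof of Theorem \ref{thm:PDE}]
Norms without a subscript are $L^2$ norms. Put $v=\partial_t\phi$ and $\beta=\theta/(1-\theta)$. As in \eqref{lenL}, we have $\int_t^\infty\|v\|\lesssim\|v(t)\|^{1/\beta}$. The section $v$ solves
\[
B\,\partial_tv=Av-(\partial_tB)v,
\]
where $A=D\mathcal M(\phi)$ is self-adjoint and converges to the elliptic operator $A_0=D\mathcal M(0)$. By parabolic estimates, $\|v\|_{C^j}$ is integrable for every $j$.

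Start from a late time with $v\neq0$, and put $\lambda(t)=-\pair{Av,v}/\pair{Bv,v}$. The Cauchy--Schwarz and G\aa rding inequalities show that $\lambda$ is bounded below and that $\lambda'\le C\|v\|_{C^2}(1+|\lambda|)$. Also $\frac12(\log\pair{Bv,v})'=-\lambda+o(1)$. So $v$ never vanishes, and $\lambda$ has a limit $\lambda_\infty\ge0$.

Every sequence of normalized time translates of $v$ subconverges smoothly to a solution of $\partial_tv=A_0v$ with constant quotient $\lambda_\infty$. Such a solution lies in $\mathcal K=\ker(A_0+\lambda_\infty)$. If $\Pi$ is the projection onto $\mathcal K$, it follows that
\begin{equation}\label{dom}
\|v-\Pi v\|_{C^j}=o(\|v\|)\quad\text{for every }j.
\end{equation}
So it suffices to show that $\Pi v/\|\Pi v\|$ converges.

\smallskip\noindent\textbf{Case 1:} $\lambda_\infty>0$.

Then $\phi$ decays exponentially, and $(\Pi v)'=-\lambda_\infty\Pi v+O(e^{-ct}\|\Pi v\|)$. The direction of $\Pi v$ converges.

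\smallskip\noindent\textbf{Case 2:} $\lambda_\infty=0$.

Put $x=\Pi\phi$ and $\mathcal X=B^{-1}\mathcal M$. The difference $v-A_0\phi$ is quadratically small in $\phi$. Hence so is $\Pi v$, and by \eqref{dom} so is $v$. Elliptic estimates then give $\|\phi\|_{C^j}\lesssim|x|$ and $|x'|\lesssim|x|^2$. In particular, $(\log|x|)'\to0$.

Fix an integer $N>2\beta$. Since $A_0$ is invertible on $\mathcal K^\perp$, we can solve degree by degree for a polynomial map $U\colon\mathcal K\to C^\infty$ with $\Pi U(x)=x$, $U(x)=x+O(|x|^2)$ and
\[
\mathcal X(U)=DU\,\mathcal Y+O(|x|^N),\qquad\text{where }\mathcal Y=\Pi\mathcal X(U).
\]
The remainder $\zeta=\phi-U(x)$ lies in $\mathcal K^\perp$ and solves
\[
\partial_t\zeta=(\mathrm{id}-DU\,\Pi)\big(\mathcal X(\phi)-\mathcal X(U)\big)+O(|x|^N).
\]
Here $\mathcal X(\phi)-\mathcal X(U)-A_0\zeta$ is a second order linear operator applied to $\zeta$, whose coefficients are $O(|x|)$ in every $C^j$.

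Let $p_\pm$ be the squared norms of the components of $\zeta$ in the positive and negative spectral subspaces of $A_0$. Energy estimates give
\[
p_+'\ge cp_+-o(1)p_--C|x|^{2N},\qquad p_-'\le-cp_-+o(1)p_++C|x|^{2N}.
\]
We argue as in Merle--Zaag \cite{MZ}. The bounded function $p_+-p_-$ has derivative at least $\frac c2(p_+-p_-)-C|x|^{2N}$. Since $(\log|x|)'\to0$, it is at most $C|x|^{2N}$. The second inequality then gives $p_-\lesssim|x|^{2N}$. Hence $\|\zeta\|\lesssim|x|^N$ and $x'=\mathcal Y(x)+O(|x|^N)$.

On $\mathcal K$, define $f=\mathcal E\circ U$ and the metric $g=\pair{B(U)\,DU\,\cdot\,,DU\,\cdot\,}$. Then
\[
df=-\pair{B(U)\mathcal X(U),DU\,\cdot\,}=-g(\mathcal Y,\cdot)+O(|x|^N).
\]
Thus $x'=-\n_gf+O(|x|^N)$. By \eqref{dom}, $|x'|\asymp\|v\|$, so Proposition \ref{prop:Ck} applies to $-f$ with $q=N+1$. It shows that $x'/|x'|$ converges.
\end{proof}

\end{document}
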